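\documentclass[11pt]{amsart}
\usepackage{amssymb,amsmath,geometry,enumerate,hyperref}

\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\QQ}{\mathbb{Q}}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\lcm}{lcm}

\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Proposition}[Theorem]{Proposition}
\newtheorem{Definition}[Theorem]{Definition}

\title[Normal bases in almost linear time]{Normal bases of finite fields in almost linear time}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
We study a finite field of degree $n$ over $\FF_q$, given by an arbitrary irreducible polynomial, as a module over $\FF_q[t]/(t^n-1)$, with $t$ acting as the Frobenius map. We show that a trivialisation of this module can be found, evaluated and inverted in expected time $n^{1+\epsilon}(\log q)^{O(1)}$. The same bound follows for testing normality, for converting between the power basis and any normal basis, and for the {\em automorphism evaluation} and {\em automorphism projection} problems of Kaltofen and Shoup. For reducible moduli, we deduce that these two problems together have exactly the exponent of polynomial factorisation.
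\end{abstract}

\tableofcontents

\section{Introduction}\label{introduction}

Let $\FF_q$ be a finite field of characteristic $p$ and let $f\in\FF_q[\theta]$ be monic and irreducible of degree $n\geq2$. We consider the field $F=\FF_q[\theta]/(f)$, whose elements are stored by their coordinates in the {\em power basis} $1,\theta,\ldots,\theta^{n-1}$, and its automorphism $\tau:u\mapsto u^q$. Letting $t$ act as $\tau$ turns $F$ into a module over
$$R:=\FF_q[t]/(t^n-1).$$
By the normal basis theorem this module is free of rank one (this point of view is developed in Ore's \cite{ORE}). Its generators $\alpha$ are the {\em normal elements}, those for which $\alpha,\alpha^q,\ldots,\alpha^{q^{n-1}}$ is a basis of $F$, called a {\em normal basis}. Products are cheap in the power basis, while the iterates of $\tau$ cost nothing in a normal basis. One therefore wishes to recognise normal elements and to move quickly between the two systems of coordinates.

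Kaltofen and Shoup \cite{KAL&SHO} isolated two linear problems, transposes of each other, which govern these tasks. Given $u\in F$, {\em automorphism evaluation} asks for the value of a linearised polynomial,
\begin{equation}\label{evaluation}
c_0u+c_1u^q+\cdots+c_{n-1}u^{q^{n-1}},\qquad c_0,\ldots,c_{n-1}\in\FF_q,
\end{equation}
and {\em automorphism projection} asks, for a linear form $\lambda:F\rightarrow\FF_q$, for the sequence
\begin{equation}\label{projection}
\lambda(u),\ \lambda(u^q),\ \ldots,\ \lambda(u^{q^{n-1}}).
\end{equation}
In both cases the input and the output consist of $O(n)$ elements of $\FF_q$, although the conjugates of $u$ have $n^2$ coordinates in all.

The algorithms for normal bases of von zur Gathen and Giesbrecht \cite{GAT&GIE} and of von zur Gathen and Shoup \cite{GAT&SHO} are essentially quadratic in $n$. Kaltofen and Shoup reached the exponent $1.815$ with baby steps and giant steps, and their method was later carried over to extensions of characteristic zero by Giesbrecht, Jamshidpey and Schost \cite{GIE&JAM&SCH}. Over finite fields it benefits from faster matrix multiplication and from the modular composition of Kedlaya and Umans \cite{KED&UMA}. However, it writes down about $\sqrt n$ elements of $F$, so that it cannot go below the exponent $3/2$.

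Much faster algorithms are available in specially constructed models of $F$, by means of Gauss periods \cite{GAO} or of the elliptic periods of Couveignes and Lercier \cite{COU&LER1}. These come with their own defining polynomial. To our knowledge, no bound of exponent less than $3/2$ was known for the above problems when $f$ is part of the input.

The aim of this paper is to reach the optimal exponent $1$ for all $n$, $q$ and $f$, with every precomputation included in the cost. The ingredients are described below in the order that best explains their role. After a small extension of the constants we can work with a field $L$ of degree $n$ over $k=\FF_Q$, where $Q\geq256n^2$. We denote by $\sigma$ the $Q$-th power map.

\subsubsection*{First ingredient}
Suppose that we have an elliptic curve $E$ over $k$, a point $T\in E(k)$ of order $n$, and a point $P\in E(L)$ such that
\begin{equation}\label{lang}
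\sigma P=P+T.
\end{equation}
Let $g$ be a function of degree two on $E$. The conjugates of $g(P)$ are the values at $P$ of the translates of $g$, and a linear combination of them is the value at $P$ of one function of degree $O(n)$. This is the principle of the elliptic bases of Couveignes and Lercier, and we use the functions that they introduced in \cite{COU&LER1}. As in their construction of irreducible polynomials \cite{COU&LER2}, a curve is found by random trials. We give the required count in \S \ref{curves}, in a form that allows $p$ to divide $n$.

\subsubsection*{Second ingredient}
We have to solve (\ref{lang}) {\em inside the given field} $L$. This equation was brought to bear on arbitrary presentations of finite fields by Narayanan \cite{NAR}, and the cost of solving it is what keeps his running time from being almost linear for general $n$. The obvious method multiplies a random point $U\in E(L)$ by an integer with about $n\log Q$ bits, which takes quadratic time. We use a closed formula instead. Write $N=\#E(k)=Q+1-a$. Then
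\begin{equation}\label{closed-formula}
P=(a-1)U-\sigma U-\frac Nn\sum_{i=0}^{n-1}i\,\sigma^iU\qquad\text{satisfies}\qquad \sigma P-P=\frac Nn\sum_{i=0}^{n-1}\sigma^iU,
\end{equation}
and the two sums can be computed with $O(\log n)$ modular compositions. See \S \ref{resolvent}.

\subsubsection*{Third ingredient}
From $P$ we obtain one normal element $\nu$ of $L$, and two isomorphisms of modules over $R_k:=k[t]/(t^n-1)$:
$$R_k\xrightarrow{\ \mathcal{E}\ }L\xrightarrow{\ \mathcal{F}\ }R_k.$$
They solve (\ref{evaluation}) and (\ref{projection}) for the single element $u=\nu$. Their composite is the multiplication by a unit of $R_k$, so each of them inverts the other up to a product of polynomials. As $R_k$ is commutative, what holds for $\nu$ then spreads to all the elements of $L$. This is done in \S \ref{two-maps}.

To state the outcome, we introduce the pairing
$$\langle v,u\rangle:=\sum_{i=0}^{n-1}\Tr_{F/\FF_q}\big(v\,u^{q^i}\big)t^i\in R,\qquad u,v\in F.$$
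In the three statements below $\epsilon>0$ is arbitrary, $C$ is an absolute constant, and the implied constants depend on $\epsilon$ only.

\medskip

\noindent{\bf Theorem A.} {\em There is a Las Vegas algorithm which, given $f$, constructs an isomorphism of $R$-modules $\Phi:R\rightarrow F$ in an expected number of $O(n^{1+\epsilon}(\log q)^C)$ bit operations. Once this is done, $\Phi$, $\Phi^{-1}$ and $\langle\cdot,\cdot\rangle$ can be evaluated deterministically in $O((n\log q)^{1+\epsilon})$ bit operations.}

\medskip

In particular, the algorithm finds the normal element $\Phi(1)$. The consequences for normal bases are the following (see \S \ref{normal-bases}).

\medskip

\noindent{\bf Theorem B.} {\em After the precomputation of Theorem A, each of the following tasks can be done deterministically in $O((n\log q)^{1+\epsilon})$ bit operations.
\begin{enumerate}
\item Automorphism evaluation {\rm(\ref{evaluation})} and automorphism projection {\rm(\ref{projection})}.
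\item Given $u\in F$, compute its annihilator in $\FF_q[t]$. In particular, decide whether $u$ is normal.
\item Given any normal element $\beta$, convert an element of $F$ from the power basis to the normal basis of $\beta$ and back, multiply in that basis, and compute the generator of the dual basis.
\item Given $c_0,\ldots,c_{n-1}\in\FF_q$ and $v\in F$, decide whether $\sum_ic_iX^{q^i}=v$ has a solution in $F$, and if so find one.
\end{enumerate}}

\medskip

The problems (\ref{evaluation}) and (\ref{projection}) also make sense for reducible $f$, and Kaltofen and Shoup reduced the factorisation of $f$ to them. Theorem B gives the opposite reduction. This adds to the problems that Guo, Narayanan and Umans \cite{GUO&NAR&UMA} related to factorisation, here with no loss in the exponent (see \S \ref{reducible} for the precise formulation of the two problems).

\medskip

\noindent{\bf Theorem C.} {\em Let $\gamma\geq1$ be a real number. The following are equivalent.
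\begin{enumerate}
\item For every $\epsilon>0$, polynomials of degree $n$ over $\FF_q$ can be factored by a Las Vegas algorithm in expected time $n^{\gamma+\epsilon}(\log 2q)^{O(1)}$.
\item The same bound holds for automorphism evaluation and automorphism projection modulo an arbitrary squarefree polynomial of degree $n$.
\end{enumerate}}

\subsubsection{Remark} Our results have the following limits. The precomputation is randomised, and the constant $C$ comes from counting points on elliptic curves over $k$. It is therefore the exponent of $n$ that is optimal in the precomputation, and not that of $\log q$. The curve depends only on $q$ and $n$ and can be reused for all $f$. We rely on \cite{KED&UMA}, so our bounds count bit operations and not arithmetic operations in $\FF_q$. Finally, Theorem C does not by itself improve the exponent $3/2$ for factorisation obtained in \cite{KED&UMA}.

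\subsection{General notation}
The following notation is used throughout.
\begin{itemize}
\item $k=\FF_Q$ is a finite field of characteristic $p$, and $L=k[\theta]/(f)$ is a field of degree $n\geq2$ over $k$.
\item $\sigma$ is the $Q$-th power map. It also denotes the Frobenius endomorphism of an elliptic curve over $k$.
\item $\Tr=1+\sigma+\cdots+\sigma^{n-1}$, on $L$ and on $E(L)$.
\item $R_k=k[t]/(t^n-1)$.
\item $\varphi$ is Euler's function. We use the estimate $\varphi(m)/m\gg1/\log 2m$.
\item Logarithms are in base $2$. The constants implied by $\gg$ are absolute.
\end{itemize}

\section{Computing in a given extension}\label{tools}

This section collects the algorithmic tools. In \S \ref{model} we fix the model and state the results that we borrow. We then treat traces in \S \ref{traces} and the iterates of $\sigma$ in \S \ref{iterates}. The techniques of this section are known, and we include short proofs of the exact statements that we need.

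\subsection{The model of computation}\label{model}

The field $k$ is given as a quotient of $\FF_p[Z]$, and we count bit operations on a random access machine, as in \cite{KED&UMA}.

\begin{Definition}
{\em A computation is {\em fast} if, for every $\epsilon>0$, it can be done deterministically in $O((n\log Q)^{1+\epsilon})$ bit operations. It is {\em affordable} if, for every $\epsilon>0$, it can be done by a Las Vegas algorithm in an expected number of $O(n^{1+\epsilon}(\log Q)^C)$ bit operations, with $C$ an absolute constant.}
\end{Definition}

For polynomials of degree $O(n)$ over $k$, the following operations are fast (see \cite[Chapters 8--12]{GAT&GER}):
\begin{itemize}
\item products, Euclidean division and the extended Euclidean algorithm, hence also the arithmetic of $L$ and of $R_k$;
\item evaluation at $O(n)$ points, simultaneous reduction modulo polynomials of total degree $O(n)$, and Chinese remaindering;
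\item the sum of rational functions of total degree $O(n)$;
\item the recovery of a rational function vanishing at infinity, with denominator of degree $\leq n$, from the first $2n$ terms of its expansion in $1/z$.
\end{itemize}
We also need the next result, from \cite[\S 7]{KED&UMA}. A linear form is given by its values on the power basis.

\begin{Theorem}[Kedlaya--Umans]\label{KU}
Let $\xi\in L$. The following computations are fast.
\begin{enumerate}
\item Given $g\in k[z]$ of degree $<n$, compute $g(\xi)$.
\item Given a linear form $\lambda:L\rightarrow k$, compute $\lambda(\xi^j)$ for $0\leq j<n$.
\end{enumerate}
\end{Theorem}

In particular, if $\sigma^j(\theta)$ is known then applying $\sigma^j$ to an element of $L$ is fast. The computation of $\sigma(\theta)=\theta^Q$ by repeated squaring is affordable.

\subsection{Traces}\label{traces}

For $v,\xi\in L$ we set
\begin{equation}\label{rho}
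\rho_{v,\xi}(z):=\sum_{i=0}^{n-1}\frac{\sigma^iv}{z-\sigma^i\xi}=\sum_{j\geq0}\Tr(v\xi^j)z^{-j-1}\in k(z).
\end{equation}

\begin{Lemma}\label{lemma-traces}
The following computations are fast.
\begin{enumerate}
\item Passing from $v\in L$ to the linear form $u\mapsto\Tr(vu)$, and back.
\item Given $v,\xi\in L$, computing $\rho_{v,\xi}$ as a reduced fraction.
\end{enumerate}
\end{Lemma}

\begin{proof}
Let $r\in k[z]$ be the polynomial of degree $<n$ with $r(\theta)=vf'(\theta)$. Comparing residues gives $\rho_{v,\theta}=r/f$. Hence the values $\Tr(v\theta^j)$ for $j<n$ are obtained from $r$ by a division of power series, and $r$ is recovered from them by a product. Since $f'(\theta)$ is invertible, this proves (1).

For (2) we apply Theorem \ref{KU} (2) to the forms attached to $v$ and to $v\xi^n$. This gives the first $2n$ terms of (\ref{rho}), and the denominator of $\rho_{v,\xi}$ has degree $\leq n$.
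\end{proof}

Part (1) and its proof remain valid for $k[\theta]/(f)$ with $f$ squarefree.

\subsection{Iterates of the Frobenius map}\label{iterates}

We use the doubling method of von zur Gathen and Shoup \cite{GAT&SHO}.

\begin{Lemma}\label{lemma-doubling}
Let $E$ be an elliptic curve over $k$, in Weierstrass form, and let $U\in E(L)$. The computation of $\Tr U$ and of $\sum_{i=0}^{n-1}i\,\sigma^iU$ is affordable.
\end{Lemma}

\begin{proof}
Set $S_j=\sum_{i<j}\sigma^iU$ and $W_j=\sum_{i<j}i\,\sigma^iU$. We have
$$S_{j+l}=S_j+\sigma^jS_l,\qquad W_{j+l}=W_j+\sigma^j(W_l+jS_l).$$
Thus the triple $(\sigma^j(\theta),S_j,W_j)$ of index $j+l\leq n$ is obtained from those of indices $j$ and $l$ by $O(1)$ applications of $\sigma^j$ and $O(\log n)$ additions on $E(L)$. The index $n$ is reached in $O(\log n)$ such steps.
\end{proof}

The next lemma is close to the root extraction of Doliskani and Schost \cite{DOL&SCH}.

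\begin{Lemma}\label{lemma-quadratic}
Given a separable quadratic polynomial over $L$, it is affordable to decide whether it splits, and to find its roots if it does.
\end{Lemma}

\begin{proof}
Let $B$ be the quotient of $L[y]$ by this polynomial. The $Q$-th power map is an automorphism $\sigma$ of $B$, and $\sigma^j(u_0+u_1y)=\sigma^j(u_0)+\sigma^j(u_1)\sigma^j(y)$ for $u_0,u_1\in L$. As in the previous proof, it is affordable to compute $\sigma^n(y)$ and, for $w\in B$, the element $s=\sum_{i<n}\sigma^iw$. The polynomial splits if and only if $\sigma^n(y)=y$.

In this case $B\cong L\times L$. If $w$ is uniformly random, then $s$ corresponds to a uniformly random pair $(r_1,r_2)\in k\times k$. With probability at least $1/2$ we have $r_1\neq r_2$, that is, $s=s_0+s_1y$ with $s_1\neq0$. The characteristic polynomial of $s$ over $L$ is $(Z-r_1)(Z-r_2)$. It has its coefficients and its roots in $k$, and the roots are found in expected time $(\log 2Q)^{O(1)}$ by \cite[Chapter 14]{GAT&GER}. The required roots are the $(r_i-s_0)/s_1$.
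\end{proof}

\section{A point on which Frobenius acts by translation}\label{point}

In this section and in \S\S \ref{elliptic-basis}--\ref{maps-EF} we assume that
\begin{equation}\label{Q-large}
Q\geq256n^2.
\end{equation}
Elliptic curves are given by equations $y^2+a_1xy+a_3y=x^3+a_2x^2+a_4x+a_6$ with origin $O$. Our goal is the following result, whose proof occupies \S \ref{curves} and \S \ref{resolvent}.

\begin{Theorem}\label{theorem-point}
Given $L$, it is affordable to find an elliptic curve $E$ over $k$, points $S,T\in E(k)$ and a point $P\in E(L)$ such that $T$ has order $n$ and
$$\sigma P=P+T,\qquad nP\neq O,\qquad nS\neq O.$$
\end{Theorem}

\subsection{Suitable curves}\label{curves}

By Hasse's bound and (\ref{Q-large}), the number $N=\#E(k)$ of points of an elliptic curve over $k$ satisfies $N\geq Q/2\geq128n^2$. In particular,
\begin{equation}\label{negligible}
\frac{n+4}N\leq\frac{\varphi(n)}{2n}.
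\end{equation}

\begin{Definition}
{\em The curve $E$ is {\em suitable} if $n$ divides $N$ and if the group $(N/n)E(k)$ contains a point of order $n$.}
\end{Definition}

Suppose that $E$ is suitable. For each prime $\ell\mid n$, the $\ell$-primary part of $E(k)$ then contains an element whose order is the exact power of $\ell$ dividing $N$, so it is cyclic. It follows that
\begin{equation}\label{G}
G:=(N/n)E(k)=E(k)[n]
\end{equation}
is cyclic of order $n$. Conversely, if $E(k)$ is cyclic and $n\mid N$, then $E$ is suitable.

We estimate the proportion of such curves following Lenstra \cite[\S 1]{LEN}. For a negative discriminant $D$, let $h(D)$ be the class number of the quadratic order of discriminant $D$. We use two classical facts.
\begin{itemize}
\item[(i)] Let $a$ be an integer with $a^2<4Q$ and $p\nmid a$. Up to $k$-isomorphism there are exactly $h(a^2-4Q)$ elliptic curves over $k$ with $Q+1-a$ points and with $\End(E)=\ZZ[\sigma]$. This is due to Deuring and Waterhouse; see \cite{WAT} and \cite[\S 4]{SCH2}.
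\item[(ii)] Let $\chi_{D_0}$ be the quadratic character of a fundamental discriminant $D_0$. We have $L(1,\chi_{D_0})\gg1/\log Q$ for all $D_0$ with $-4Q\leq D_0<0$, with at most one exception. This follows from the theorems of Landau and Page; see \cite[Chapter 11]{MON&VAU}.
\end{itemize}

\begin{Lemma}\label{lemma-count}
A uniformly random $(a_1,a_2,a_3,a_4,a_6)\in k^5$ defines an elliptic curve with $E(k)$ cyclic and $n\mid N$ with probability $\gg1/(n\log^2Q)$.
\end{Lemma}

\begin{proof}
We consider the integers $a$ such that
$$|a|\leq\sqrt Q,\qquad a\equiv Q+1\pmod n,\qquad p\nmid a.$$
The first two conditions define an arithmetic progression with at least $2\sqrt Q/n-1$ terms. If $p\mid n$, all its terms are congruent to $1$ modulo $p$. Otherwise, no two consecutive terms are both divisible by $p$. So there are at least $\sqrt Q/n-1$ such integers.

Write $D=a^2-4Q=e^2D_0$ with $D_0$ fundamental, and let $\varpi$ be a root of $X^2-aX+Q$. Since $p\nmid a$, the ideals $(\varpi)$ and $(\overline\varpi)$ of the ring of integers of $\QQ(\sqrt{D_0})$ are coprime, and their product is $(Q)$. Thus $p$ splits, and $D_0$ determines $\varpi$ up to conjugation and units. At most six values of $a$ therefore correspond to the exceptional discriminant in (ii), and we discard them. By (\ref{Q-large}), at least $\sqrt Q/(2n)$ values remain. For each of them $3Q\leq|D|\leq4Q$, and the class number formula gives
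$$h(D)=\frac{\sqrt{|D|}}{\pi}L(1,\chi_{D_0})\prod_{\ell\mid e}\Big(1-\frac{\chi_{D_0}(\ell)}\ell\Big)\gg\frac{\sqrt Q}{\log Q}\cdot\frac{\varphi(e)}e\gg\frac{\sqrt Q}{\log^2Q}.$$

Let $E$ be one of the curves counted in (i). Then $n\mid N$. Moreover $E(k)$ is cyclic. Indeed its $p$-primary part is always cyclic, and if we had $E[\ell]\subset E(k)$ for a prime $\ell\neq p$, then $(\sigma-1)/\ell$ would belong to $\End(E)=\ZZ[\sigma]$.

As $D<-4$, the curve $E$ has two automorphisms. The group of changes of Weierstrass coordinates has order $Q^3(Q-1)$, so the class of $E$ is drawn with probability $(Q-1)/(2Q^2)\geq1/(4Q)$. The total probability is
$$\gg\frac{\sqrt Q}n\cdot\frac{\sqrt Q}{\log^2Q}\cdot\frac1Q,$$
as claimed.
\end{proof}

\begin{Proposition}\label{prop-curve}
It is affordable to find a suitable curve together with its number of points.
\end{Proposition}

\begin{proof}
We first factor $n$ by trial division. We then repeat the following trial. Draw a random Weierstrass equation and, if it is non-singular, compute $N$. If $n\mid N$, draw a uniformly random $S\in E(k)$ with $2S\neq O$, and accept the curve if $(N/n)S$ has order $n$.

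An accepted curve is suitable. A trial takes expected time $(\log Q)^{O(1)}$, since points can be counted in polynomial time by Schoof's algorithm \cite{SCH1} (for $p\leq3$ one can use \cite{LAU&WAN}). By (\ref{negligible}), a curve as in Lemma \ref{lemma-count} is accepted with probability at least $\varphi(n)/n-4/N\geq\varphi(n)/(2n)$. So the expected number of trials is $O(n\log^3Q)$.
\end{proof}

\subsection{The resolvent}\label{resolvent}

We fix a suitable curve $E$ and write $N=Q+1-a$. The relation $\sigma^2-a\sigma+Q=0$ in $\End(E)$ can be rewritten as
\begin{equation}\label{dual}
(\sigma-1)(a-1-\sigma)=N.
\end{equation}

\begin{Lemma}\label{lemma-resolvent}
Let $U\in E(L)$, and set $W=\sum_{i=0}^{n-1}i\,\sigma^iU$ and $P_0=(a-1-\sigma)U-(N/n)W$. Then
$$\sigma P_0-P_0=(N/n)\Tr U.$$
\end{Lemma}

\begin{proof}
Since $\sigma^nU=U$, we have
$$(\sigma-1)W=(n-1)\sigma^nU-\sum_{i=1}^{n-1}\sigma^iU=nU-\Tr U.$$
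By (\ref{dual}), $(\sigma-1)P_0=NU-(N/n)(nU-\Tr U)=(N/n)\Tr U$.
\end{proof}

\begin{Lemma}\label{lemma-surjective}
The map $\Tr:E(L)\rightarrow E(k)$ is surjective.
\end{Lemma}

\begin{proof}
The endomorphism $\Tr$ of $E$ is non-zero because $(\sigma-1)\Tr=\sigma^n-1$. So every $S\in E(k)$ is equal to $\Tr U$ for some point $U$ over an algebraic closure of $k$. Then $(\sigma^n-1)U=(\sigma-1)S=O$, which means that $U\in E(L)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{theorem-point}]
We choose $E$ by Proposition \ref{prop-curve}. To draw a point of $E(L)$, we take a uniformly random abscissa in $L$. If the resulting equation in $y$ is separable and split, we take one of its two roots at random (Lemma \ref{lemma-quadratic}), and otherwise we start again. By Hasse's bound this needs $O(1)$ attempts on average. It produces a point $U$ which is uniformly distributed among those with $2U\neq O$. We then compute
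$$S=\Tr U,\qquad T=(N/n)S,$$
and we repeat until $T$ has order $n$ and $nS\neq O$.

If $U$ were uniform in the whole of $E(L)$, then $S$ would be uniform in $E(k)$ by Lemma \ref{lemma-surjective}. By (\ref{G}), $T$ would have order $n$ with probability $\varphi(n)/n$, and we would have $nS=O$ with probability $n/N$. At most four points $U$ have been excluded. In view of (\ref{negligible}), the probability of success is at least $\varphi(n)/(2n)$, so $O(\log n)$ repetitions are expected.

We now compute the point $P_0$ of Lemma \ref{lemma-resolvent}. This is affordable by Lemma \ref{lemma-doubling}, since the integers $a-1$ and $N/n$ have $O(\log Q)$ bits. We have $\sigma P_0=P_0+T$. We take $P=P_0$ if $nP_0\neq O$, and $P=P_0+S$ otherwise.
\end{proof}

\subsubsection{Remark} Here is one way to understand Lemma \ref{lemma-resolvent}. The point $(N/n)\Tr U$ lies in $G$, and by (\ref{dual}) we would like to divide it by $\sigma-1$ by applying $(a-1-\sigma)\Tr/n$ to $U$. Dividing a point by $n$ is expensive. But $\Tr\equiv n$ modulo $\sigma-1$ in $\ZZ[\sigma]$, so (\ref{dual}) shows that $(a-1-\sigma)\Tr$ is already divisible by $n$ in $\ZZ[\sigma]$. Up to a multiple of $(N/n)\Tr$, the quotient is the endomorphism $U\mapsto P_0$.

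\section{Two maps between $R_k$ and $L$}\label{two-maps}

We fix $E,S,T,P$ as in Theorem \ref{theorem-point}, so that $T$ generates $G$, and we write $P=(\xi,\eta)$. Until \S \ref{descent}, $L$ is an $R_k$-module with $t$ acting as $\sigma$. We construct a normal element in \S \ref{elliptic-basis} and study the maps $\mathcal{E}$ and $\mathcal{F}$ in \S \ref{maps-EF}. Theorem A is proved in \S \ref{descent}.

\subsubsection*{An example} The reader may find it helpful to keep in mind the case of the multiplicative group. Suppose that $k$ contains a root of unity $\zeta$ of order $n$, and that $\xi\in L^\times$ satisfies $\sigma\xi=\zeta\xi$. Then
$$\sum_{i=0}^{n-1}c_i\,\sigma^i\Big(\frac1{\xi-1}\Big)=\sum_{i=0}^{n-1}\frac{c_i\zeta^{-i}}{\xi-\zeta^{-i}}.$$
We can add the $n$ simple fractions in $k(z)$ first, and substitute $z=\xi$ only once. In general $\zeta$ generates an extension of $\FF_q$ of degree comparable to $n$, and this is why an elliptic curve is needed.

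\subsection{The elliptic basis}\label{elliptic-basis}

The material of this subsection is a variant of the construction of Couveignes and Lercier \cite{COU&LER1}. For $0<j<n$ we write $jT=(x_j,y_j)$ and we set
$$e_j:=\frac{y-y_j}{x-x_j}\in k(E),\qquad e_0=e_n:=0.$$
For $0<j<n$ the function $e_j$ has simple poles at $O$ and at $-jT$, and no other pole. This includes the case $2jT=O$, where $y-y_j$ vanishes to order $1$ and $x-x_j$ to order $2$ at $jT$. We normalise the invariant differential so that it is $(1+O(z))dz$ in the local parameter $z=-x/y$ at $O$. Its product with $e_j$ then has residue $-1$ at $O$, hence residue $1$ at $-jT$.

A comparison of residues shows that there are constants $\kappa_i\in k$ such that
\begin{equation}\label{translation}
e_1(X+iT)=e_{i+1}(X)-e_i(X)+\kappa_i,\qquad0\leq i<n.
\end{equation}
Since $S\notin G$, we obtain $\kappa_i$ by substituting $X=S$. The computation of all the $x_j,y_j,\kappa_i$ takes $O(n)$ operations in $k$.

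As $\sigma P\neq P$, we have $P\notin G$. In particular $\xi\neq x_j$ for all $j$, and we can set
$$w_j:=e_j(P)=\frac{\eta-y_j}{\xi-x_j}\in L\quad(0<j<n),\qquad w_0=w_n:=0.$$
From (\ref{translation}) and $\sigma^iP=P+iT$ we deduce
\begin{equation}\label{conjugates}
\sigma^iw_1=w_{i+1}-w_i+\kappa_i,\qquad0\leq i<n.
\end{equation}
Summing over $i$ gives $\Tr w_1=\sum_i\kappa_i$.

\begin{Lemma}\label{lemma-basis}
The elements $1,w_1,\ldots,w_{n-1}$ form a basis of $L$ over $k$.
\end{Lemma}

\begin{proof}
The functions $1,e_1,\ldots,e_{n-1}$ are linearly independent, as one sees from their poles. Let $g$ be a non-zero $k$-linear combination of them, and suppose that $g(P)=0$. Applying the powers of $\sigma$, we find that $g$ vanishes at the $n$ distinct points $P+iT$. Its poles are simple and lie in $G$, so its divisor is
$$\sum_{i=0}^{n-1}(P+iT)-\sum_{i=0}^{n-1}(iT).$$
This forces $nP=O$, a contradiction.
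\end{proof}

We set $\delta=0$ if $\Tr w_1\neq0$, and $\delta=1$ otherwise. We define $\nu:=w_1+\delta$.

\begin{Lemma}\label{lemma-normal}
The element $\nu$ generates the $R_k$-module $L$.
\end{Lemma}

\begin{proof}
By (\ref{conjugates}) and Lemma \ref{lemma-basis}, this module is generated by $1$ and $w_1$. As the trace form is non-zero, $\Tr1$ and $\Tr w_1$ cannot both vanish. Hence $\Tr\nu\neq0$.

The module $L$ is free of rank one, so it suffices to show that $\nu\notin\mathfrak{m}L$ for every maximal ideal $\mathfrak{m}$ of $R_k$. If $\mathfrak{m}=(t-1)$, this holds because $\Tr$ vanishes on $\mathfrak{m}L$. Otherwise $t-1$ is invertible modulo $\mathfrak{m}$ and kills $1\in L$, so $1\in\mathfrak{m}L$. The non-zero module $L/\mathfrak{m}L$ is then generated by the class of $w_1$, which is also the class of $\nu$.
\end{proof}

\subsection{The maps $\mathcal{E}$ and $\mathcal{F}$}\label{maps-EF}

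For $c=\sum_{i<n}c_it^i\in R_k$ and $v\in L$ we define
$$\mathcal{E}(c):=\sum_{i=0}^{n-1}c_i\,\sigma^i\nu\in L,\qquad\mathcal{F}(v):=\sum_{i=0}^{n-1}\Tr(v\,\sigma^i\nu)\,t^i\in R_k.$$
The map $\mathcal{E}$ is $R_k$-linear. So is $\mathcal{F}$, because $\Tr(\sigma v\cdot\sigma^i\nu)=\Tr(v\,\sigma^{i-1}\nu)$. Both are bijective, by Lemma \ref{lemma-normal} and the non-degeneracy of the trace pairing.

\begin{Proposition}\label{prop-EF}
The evaluation of $\mathcal{E}$, $\mathcal{F}$ and $\mathcal{E}^{-1}$ is fast.
\end{Proposition}

\begin{proof}
We start with $\mathcal{E}$. By (\ref{conjugates}),
$$\mathcal{E}(c)=\sum_{i=0}^{n-1}c_i(\kappa_i+\delta)+\sum_{j=1}^{n-1}b_jw_j,\qquad b_j:=c_{j-1}-c_j.$$
We compute $H=\prod_{j=1}^{n-1}(z-x_j)$ and the polynomials $H_0,H_1\in k[z]$ defined by
$$\frac{H_0}H=\sum_{j=1}^{n-1}\frac{b_j}{z-x_j},\qquad\frac{H_1}H=\sum_{j=1}^{n-1}\frac{b_jy_j}{z-x_j}.$$
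All three have degree $<n$, and $H(\xi)\neq0$. Then
$$\sum_{j=1}^{n-1}b_jw_j=\frac{\eta H_0(\xi)-H_1(\xi)}{H(\xi)},$$
which we obtain with three applications of Theorem \ref{KU} (1).

We turn to $\mathcal{F}$. Again by (\ref{conjugates}),
$$\Tr(v\,\sigma^i\nu)=\Tr(vw_{i+1})-\Tr(vw_i)+(\kappa_i+\delta)\Tr v,$$
so it is enough to compute $\Tr v$ and all the $\Tr(vw_j)$. No conjugate of $\xi$ is equal to $x_j\in k$, so the rational functions (\ref{rho}) are regular at $x_j$, and
$$\Tr(vw_j)=y_j\,\rho_{v,\xi}(x_j)-\rho_{v\eta,\xi}(x_j),\qquad0<j<n.$$
We compute the two reduced fractions by Lemma \ref{lemma-traces}. We then evaluate their numerators and denominators at the $n-1$ points $x_j$ simultaneously.

Finally, $\mathcal{F}\circ\mathcal{E}$ is an automorphism of the $R_k$-module $R_k$. It is therefore the multiplication by the unit $\mathcal{F}(\nu)$, and
$$\mathcal{E}^{-1}(v)=\mathcal{F}(v)/\mathcal{F}(\nu).\qedhere$$
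\end{proof}

\subsection{Return to the ground field}\label{descent}

We come back to the setting of the introduction, where $q$ and $n$ are arbitrary.

\begin{proof}[Proof of Theorem A]
If $q\geq256n^2$ we set $m=1$ and $k=\FF_q$. Otherwise, let $m$ be the least prime which is $\geq8+2\log n$ and does not divide $n$. Chebyshev's estimates give $m=O(\log n)$. We set $Q=q^m$, so that (\ref{Q-large}) holds and $\log Q=O(\log^2n)$. In this case we construct $k=\FF_Q$ as an extension of $\FF_q$, together with a presentation over $\FF_p$, in expected time $(\log 2n)^{O(1)}$. Converting an element between the two presentations costs no more. In both cases, fast and affordable computations over $k$ obey the two bounds of Theorem A.

Since $m$ is prime to $n$, the polynomial $f$ remains irreducible over $k$, and $L=k[\theta]/(f)=F\otimes_{\FF_q}k$. We extend $\tau$ to $L$ by $k$-linearity, so that $\sigma=\tau^m$. The pairing $\langle\cdot,\cdot\rangle$ extends to $L$ by the formula $\langle v,u\rangle=\sum_i\Tr(v\,\tau^iu)t^i$. It satisfies
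\begin{equation}\label{sesquilinear}
\langle c(\tau)v,u\rangle=c(t)\langle v,u\rangle,\qquad\langle v,c(\tau)u\rangle=c(t^{-1})\langle v,u\rangle,\qquad c\in R_k.
\end{equation}

We apply Theorem \ref{theorem-point} and compute the data of \S \ref{elliptic-basis}. Let $\iota$ be the automorphism of $R_k$ given by $t\mapsto t^m$, which only permutes coefficients, and set $\Psi=\iota\circ\mathcal{E}^{-1}$. By construction,
$$u=\Psi(u)(\tau)\,\nu,\qquad\langle v,\nu\rangle=\iota(\mathcal{F}(v)),\qquad u,v\in L.$$
Thus $\Psi:L\rightarrow R_k$ is an isomorphism of $R_k$-modules, where $t$ now acts on $L$ as $\tau$. By Proposition \ref{prop-EF}, $\Psi$ and $\Psi^{-1}$ are fast. So is the pairing, because (\ref{sesquilinear}) gives
$$\langle v,u\rangle=\iota(\mathcal{F}(v))\cdot\Psi(u)(t^{-1}).$$

An element $\alpha\in F$ generates $F$ over $R$ if and only if it generates $L$ over $R_k$, that is, if and only if $\Psi(\alpha)$ is a unit. A uniformly random $\alpha\in F$ has this property with probability $\gg1/\log n$, by \cite{GAT&GIE}. We draw elements until we find one, and we define $\Phi(c):=c(\tau)\alpha$ for $c\in R$. Then
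$$\Phi(c)=\Psi^{-1}\big(c\,\Psi(\alpha)\big),\qquad\Phi^{-1}(v)=\Psi(v)/\Psi(\alpha),$$
and both are fast.
\end{proof}

\section{Applications}\label{applications}

We deduce Theorem B in \S \ref{normal-bases} and Theorem C in \S \ref{reducible}. From now on, the words {\em fast} and {\em affordable} refer to the ground field $\FF_q$.

\subsection{Normal bases}\label{normal-bases}

Through $\Phi$, each of our problems becomes a problem about polynomials modulo $t^n-1$.

\begin{proof}[Proof of Theorem B]
(1) With $c=\sum_ic_it^i$, the element (\ref{evaluation}) is $\Phi(c\,\Phi^{-1}(u))$. For (\ref{projection}), we use Lemma \ref{lemma-traces} to find $v\in F$ such that $\lambda=\Tr_{F/\FF_q}(v\,\cdot)$. The required values are the coefficients of $\langle v,u\rangle$.

(2) The annihilator of $u$ is generated by $(t^n-1)/\gcd(t^n-1,\Phi^{-1}(u))$. The element $u$ is normal if and only if this greatest common divisor is $1$.

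(3) The coordinates of $v$ in the normal basis of $\beta$ are the coefficients of $\Phi^{-1}(v)/\Phi^{-1}(\beta)$. The opposite conversion is an automorphism evaluation. To multiply two elements, we convert them to the power basis and convert their product back. The element $g=\langle\beta,\beta\rangle$ is a unit of $R$, since $v\mapsto\langle v,\beta\rangle$ is an isomorphism $F\rightarrow R$. By (\ref{sesquilinear}), $\beta^*=g^{-1}(\tau)\beta$ satisfies $\langle\beta^*,\beta\rangle=1$. This says that the conjugates of $\beta^*$ form the dual basis.

(4) Writing $X=\Phi(b)$, the equation becomes the congruence $cb\equiv\Phi^{-1}(v)$ modulo $t^n-1$. It is solved by the extended Euclidean algorithm.
\end{proof}

\subsection{Reducible moduli}\label{reducible}

In this subsection $f\in\FF_q[\theta]$ is monic and squarefree of degree $n$, with irreducible factors $f_j$ of degrees $d_j$. We write
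$$B=\FF_q[\theta]/(f)\cong\prod_jF_j,\qquad F_j=\FF_q[\theta]/(f_j),$$
and $\tau$ is the $q$-th power map of $B$. Its order is no longer bounded by $n$, and we formulate the two problems as follows. Given $f$ and $u\in B$, automorphism evaluation asks for $c(\tau)u$, where $c\in\FF_q[t]$ has degree $<2n$. Automorphism projection asks for the values $\lambda(\tau^iu)$ for $0\leq i<2n$, where $\lambda:B\rightarrow\FF_q$ is a linear form.

\begin{proof}[Proof of Theorem C]
Suppose that (1) holds. We factor $f$ and carry out the precomputation of Theorem A for each factor of degree $\geq2$ (linear factors need none). This is affordable because $\sum_jd_j^{1+\epsilon}\leq n^{1+\epsilon}$. Let $u_j$ be the image of $u$ in $F_j$.

To evaluate $c(\tau)u$, we reduce $c$ simultaneously modulo the polynomials $t^{d_j}-1$, whose degrees add up to $n$. We apply Theorem B to each $u_j$ and conclude by Chinese remaindering.

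For the projection, we write $\lambda=\Tr_{B/\FF_q}(v\,\cdot)$ by Lemma \ref{lemma-traces} (1), which holds for squarefree $f$. Let $v_j$ be the image of $v$ in $F_j$, and let $s_j\in\FF_q[t]$ be the representative of degree $<d_j$ of $\langle v_j,u_j\rangle$. Then
$$\sum_{i\geq0}\lambda(\tau^iu)t^i=\sum_j\frac{s_j(t)}{1-t^{d_j}}.$$
We add these fractions and expand the result to order $2n$. This proves (2).

The converse is the black box Berlekamp algorithm of Kaltofen and Shoup \cite{KAL&SHO}, which we recall for completeness. Squarefree decomposition \cite[Chapter 14]{GAT&GER} and irreducibility testing \cite[\S 8]{KED&UMA} are affordable, so we may suppose that $f$ is squarefree and reducible. The minimal polynomial of $\tau$ on $B$ is
$$\mu=\lcm_j(t^{d_j}-1),$$
of degree $\leq n$. The minimal polynomial of a sequence $(\lambda(\tau^iu))_i$ divides $\mu$ and is determined by its first $2n$ terms. For random $\lambda$ and $u$, it is divisible by any given prime power dividing $\mu$ with probability at least $(1-1/q)^2\geq1/4$. So $O(\log n)$ projections yield a divisor of $\mu$ which is equal to $\mu$ with probability at least $1/2$.

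We say that $f_j$ is {\em leading} if the $p$-adic valuation of $d_j$ is maximal. Recall that $F_j\cong\FF_q[t]/(t^{d_j}-1)$. The polynomial $\mu/(t-1)$ therefore kills $F_j$ if $f_j$ is not leading, and maps $F_j$ onto $\FF_q$ if it is. For a random $u\in B$ we compute $w=(\mu/(t-1))(\tau)u$. Its leading components are independent and uniform in $\FF_q$, and its other components are zero.

Let $w'=w^{(q-1)/2}$ if $q$ is odd, and $w'=w+w^2+w^4+\cdots+w^{q/2}$ if $q$ is even. We split $f$ into the coprime polynomials $\gcd(f,w')$, $\gcd(f,w'-1)$ and the remaining cofactor. This splitting is valid even if $\mu$ was computed incorrectly (we skip the step if the computed polynomial is not divisible by $t-1$). It separates a given leading factor from any other given factor with probability at least $1/4$.

We apply this procedure in rounds to all the reducible parts obtained so far. As $\gamma\geq1$, a round has expected cost $n^{\gamma+\epsilon}(\log 2q)^{O(1)}$. Among the factors not yet isolated, those whose degree has the largest $p$-adic valuation are leading in their parts, so they are all isolated after an expected number of $O(\log n)$ rounds. There are at most $1+\log n$ possible valuations. Hence $f$ is completely factored after an expected number of $O(\log^2n)$ rounds, and (1) follows.
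\end{proof}

\subsubsection{Remark} The degree $n$ of the field enters our construction only through the choice of the curve and the length of the sums in (\ref{closed-formula}). For reducible $f$ we do not know how to proceed without knowing the degrees $d_j$. By Theorem C, a way to do this at the same cost would give an almost linear algorithm for factoring polynomials over finite fields.

\end{document}
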